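\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Rem}[theorem]{Remark}
\newtheorem{Example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Riesz bases of exponentials for random fractal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two classical families of random fractal measures carry Riesz bases of exponentials, with integer frequencies and with bounds arbitrarily close to $1$. This holds for the natural measure on every non-deterministic Galton--Watson Cantor set. It thus covers fractal percolation and arbitrarily small random perturbations of the one-third Cantor measure, which itself has no Fourier frame. For the image of an Ahlfors $s$-regular measure under an $\alpha$-stable process in $\R^d$ we obtain a dichotomy: such bases exist if $\alpha s<d$, and there is no Fourier frame if $\alpha s\ge d$. These images are almost surely non-spectral. In particular, the occupation measure of Brownian motion has a Fourier frame if and only if $d\ge3$.
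\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be a finite Borel measure on $\R^d$ with compact support, and write $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$. A countable system $\{e_\lambda\}_{\lambda\in\Lambda}$ is a {\it Fourier frame} for $\mu$ if, for some $0<A\le B<\infty$,
$$
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle|^2\le B\|f\|^2\qquad\text{for all }f\in L^2(\mu).
$$
It is a {\it Riesz basis} if it is the image of an orthonormal basis under a bounded invertible operator. Riesz bases are the frames for which the resulting Fourier expansions are unique. The measure is {\it spectral} if some system of exponentials is an orthogonal basis.

\medskip

Fourier frames go back to Duffin and Schaeffer \cite{DS}. Fourier series on fractals began with the discovery by Jorgensen and Pedersen \cite{JP} that the one-fourth Cantor measure is spectral and the one-third Cantor measure is not. Strichartz \cite{St2} then asked whether frames survive when orthogonal bases fail. Lai and Wang \cite{LW} showed that they can. Their examples are infinite convolutions whose factors approach Hadamard triples at a summable rate. For the one-third Cantor measure the answer is negative, by a recent theorem of de Dios Pont, Liehr and Taylor \cite{DLT}; see also Fu, Song and Wang \cite{FSW}.

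The published constructions of Fourier frames for singular measures that we know of rest on a convolution structure with arithmetic digit sets \cite{DHL,HLL,LSX,LW}, or on projections to measures which already have frames \cite{Lev}. The basic fractals of probability theory, such as the Brownian path, the Brownian zero set and fractal percolation, offer neither. We therefore take up Strichartz's question in the following form.

\medskip

{\bf (Q):} Do random fractal measures admit Fourier frames? If so, do they admit Riesz bases of exponentials?

\medskip

For Lebesgue measure the two parts of the question have different answers. Every set of finite measure has a Fourier frame \cite{NOU}. However, Kozma, Nitzan and Olevskii \cite{KNO} found a bounded subset of $\R$ without a Riesz basis of exponentials, and it is now known that the disk has none \cite{OC,Wan}.

For random fractals the existing evidence was negative. These measures often have the fastest Fourier decay that their dimension permits \cite{Ka,SS}, that is, they are Salem measures. Such decay is one ingredient of the proof that the sphere has no Fourier frame \cite{ILLW}. Li and Liu \cite{LL} obtained Salem measures without Fourier frames from each of the standard constructions, including random Cantor sets and Brownian images. Their random examples have unequal weights or a point of abnormally large mass. In the other direction, Lai, Shi and Xie \cite{LSX} constructed spectral Salem measures, again as arithmetic convolutions. We show that for the natural measures in the standard random models, both parts of {\bf (Q)} have a positive answer, in the following strong sense.

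\begin{Def}
A non-zero finite measure $\mu$ on $\R^d$ is {\it almost spectral} if for every $0<\epsilon<1$ there is $\Lambda\subset\Z^d$ such that $\{e_\lambda\}_{\lambda\in\Lambda}$ is complete in $L^2(\mu)$ and
$$
(1-\epsilon)\|a\|\le\mu(\R^d)^{-1/2}\Big\|\sum_{\lambda\in\Lambda}a_\lambda e_\lambda\Big\|_{L^2(\mu)}\le(1+\epsilon)\|a\|\qquad\text{for all }a\in\ell^2(\Lambda).
$$
It is {\it hereditarily almost spectral} if its restriction to every Borel set of positive measure is almost spectral.
\end{Def}

For a probability measure, such a system is a Riesz basis with frame bounds $(1\pm\epsilon)^2$. This is the almost-Parseval inequality of \cite{LW}, now for the fractal measure itself.

\medskip

Our first family consists of Cantor measures whose digit set is drawn afresh in every cube. Let $b\ge2$ be an integer and let $D$ be a random subset of $\{0,\dots,b-1\}^d$ with $m:=\E\#D>1$. Attach an independent copy $D_w$ of $D$ to every finite word $w$ over $\{0,\dots,b-1\}^d$. Let $T_k$ be the set of words $w=a_1\dots a_k$ with $a_j\in D_{a_1\dots a_{j-1}}$ for all $j$, and put $x_w=\sum_ja_jb^{-j}$. The weak limit
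\begin{equation}\label{GW}
\mu=\lim_{k\to\infty}m^{-k}\sum_{w\in T_k}\delta_{x_w}
\end{equation}
exists almost surely, and it is almost surely non-zero if no $T_k$ is empty \cite{AN}. It is the natural measure on the {\it Galton--Watson Cantor set} generated by $D$. Any amount of randomness turns out to be enough.

\begin{theorem}\label{thGW}
Suppose that $D$ is not almost surely equal to a fixed set. Then, almost surely on $\{\mu\ne0\}$, the measure \eqref{GW} is hereditarily almost spectral.
\end{theorem}

By \cite{DLT}, the hypothesis cannot be dropped.

\medskip

For the second family, let $(X_t)$ be a strictly $\alpha$-stable L\'evy process in $\R^d$, $0<\alpha\le2$, such that $X_1$ is not carried by an affine hyperplane. The case $\alpha=2$ is Brownian motion. Let $\sigma$ be a probability measure on $[0,1]$ which is {\it Ahlfors $s$-regular}, $0<s\le1$. This means that $\sigma([t-r,t+r])$ is comparable to $r^s$ for $t\in\supp\sigma$ and $0<r\le1$. We consider
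\begin{equation}\label{image}
\mu(E)=\sigma\{t:X_t\in E\}.
\end{equation}

\begin{theorem}\label{thX}
Let $\mu$ be the measure \eqref{image}.

{\rm(a)} If $\alpha s<d$, then almost surely $\mu$ is hereditarily almost spectral.

{\rm(b)} If $\alpha s\ge d$, then almost surely $\mu$ has no Fourier frame.

\noindent In particular, the occupation measure of Brownian motion on $[0,1]$ has a Riesz basis of exponentials if $d\ge3$, and no Fourier frame if $d\le2$.
\end{theorem}

Finally, one cannot take $\epsilon=0$ in (a), even with real frequencies.

\begin{theorem}\label{thNS}
Almost surely, every set of mutually orthogonal exponentials for the measure \eqref{image} is finite, and $\mu$ is not spectral. If $d=1$, no two exponentials are orthogonal.
\end{theorem}

Thus the phenomenon discovered in \cite{LW} occurs with probability one, and with a basis in place of a frame, in each of these models with $\alpha s<d$.

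\medskip

The bases are built in blocks. Each block must be almost orthogonal to the earlier ones and must capture a fixed proportion of a prescribed function. Frequencies which are almost orthogonal to a given subspace are exponentially rare in its dimension, and the difficulty is to use them with a Bessel bound that does not depend on that dimension. We cut the fractal into two interlaced, conditionally independent halves and select frequencies at which the halves interfere destructively. The selection can be weighted so that neither half, on its own, sees an excess of selected frequencies. The resulting sets $\Lambda$ depend on the realization and are not explicit.

The Kadison--Singer theorem \cite{MSS} turns the weights into sets of frequencies. It was first applied to Fourier frames in \cite{NOU}. It was used to discretize frames in \cite{FS}, and to find exponential Riesz sequences for fractal measures in \cite{DEL}.

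\medskip

Section 2 contains an abstract construction of Riesz bases. In Section 3 we verify its hypothesis for a general class of random measures. Sections 4 and 5 prove Theorems \ref{thGW} and \ref{thX}(a), and Section 6 proves Theorems \ref{thNS} and \ref{thX}(b). The appendix contains the estimates on heavy balls. Positive constants $c,C$ may change from line to line, and balls are closed.

\section{Construction of Riesz bases}

Let $(u_\lambda)$ be a countable family of vectors in a separable complex Hilbert space $H$. We write $f\otimes f$ for the operator $h\mapsto\langle h,f\rangle f$. For a finitely supported real function $\nu$, let
$$
S_\nu=\sum_\lambda\nu(\lambda)\,u_\lambda\otimes u_\lambda .
$$

\begin{Def}
The family $(u_\lambda)$ has the {\it rank-one property} if there is $c_*>0$ such that, for every unit vector $f$, the operator $c_*f\otimes f$ lies in the weak operator closure of $\{S_\nu:\nu\ge0,\ S_\nu\le I\}$.
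\end{Def}

This property is unchanged if the vectors are multiplied by a non-zero scalar. By compressing the operators, it also passes to the orthogonal projections of the $u_\lambda$ onto any closed subspace.

We use two results of Marcus, Spielman and Srivastava \cite[Corollary 1.5 and Theorem 6.1]{MSS}.

\begin{enumerate}
\item[(KS1)] If $\sum_iv_i\otimes v_i\le I$ is a finite sum with $\|v_i\|^2\le\delta$, then for each $r$ the indices can be split into $r$ classes, each with $\|\sum v_i\otimes v_i\|\le(r^{-1/2}+\delta^{1/2})^2$.
\item[(KS2)] For each $\epsilon>0$ there is $R$ such that the indices of any Hermitian matrix $G$ with zero diagonal can be split into $R$ classes whose principal submatrices have norm at most $\epsilon\|G\|$.
\end{enumerate}
The first is stated there for $\sum v_i\otimes v_i=I$. Our form follows by adding short vectors.

\begin{Lem}\label{select}
For $0<\epsilon<1$ there is $R=R(\epsilon)$ with the following property. Suppose that $\|u_\lambda\|=1$, $\nu\ge0$ and $S_\nu\le I$, and that $a$ is a real function with $\sum\nu(\lambda)a(\lambda)>0$. Then there is a finite set $\Gamma$ whose Gram matrix $(\langle u_\lambda,u_{\lambda'}\rangle)_{\lambda,\lambda'\in\Gamma}$ is within $\epsilon$ of $I$ in norm, and
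$$
\sum_{\lambda\in\Gamma}a(\lambda)\ge\frac1{2R}\sum_\lambda\nu(\lambda)a(\lambda).
$$
\end{Lem}

\begin{proof}
Decrease $\nu$ slightly, losing at most half of $\sum\nu a$, so that $N\nu$ is integer-valued for some $N$. List each $u_\lambda$ exactly $N\nu(\lambda)$ times. Apply (KS1) to the vectors $u_\lambda/\sqrt N$ with $r=N$. This splits the list into $N$ classes whose Gram matrices satisfy $0\le G\le4I$. Applying (KS2) to each $G-I$, we obtain $NR$ classes with Gram matrices within $\epsilon$ of $I$. Since $\epsilon<1$, no class contains a repetition. The sum of $a$ over the whole list is $N\sum\nu a$, so one of the classes will do.
\end{proof}

\begin{theorem}\label{basis}
Suppose that the unit vectors $(u_\lambda)$ have the rank-one property. Then for every $0<\epsilon<1$ there is $\Lambda$ such that $\{u_\lambda\}_{\lambda\in\Lambda}$ is complete in $H$ and
$$
(1-\epsilon)\|a\|\le\Big\|\sum_{\lambda\in\Lambda}a_\lambda u_\lambda\Big\|\le(1+\epsilon)\|a\|\qquad\text{for all }a\in\ell^2(\Lambda).
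$$
\end{theorem}

\begin{proof}
Let $\epsilon'=\epsilon/3$ and $R=R(\epsilon')$, and take $\eta_i>0$ with $2\sum\eta_i\le\epsilon'^2$. Let $(g_i)$ be a dense sequence in $H$ in which every term occurs infinitely often. We choose finite sets $\Gamma_i$ inductively. Let $V_i$ be the span of the vectors indexed by $\Gamma_1\cup\dots\cup\Gamma_i$, and let $P_i$ be the orthogonal projection onto $V_i$, with $V_0=\{0\}$.

If $g_i\in V_{i-1}$, take $\Gamma_i=\emptyset$. Otherwise let $f$ be the unit vector in the direction of $g_i-P_{i-1}g_i$, and put
$$
a(\lambda)=|\langle f,u_\lambda\rangle|^2-\eta_i^{-1}\|P_{i-1}u_\lambda\|^2 .
$$
Then $\sum\nu a=\langle S_\nu f,f\rangle-\eta_i^{-1}\operatorname{tr}(P_{i-1}S_\nu P_{i-1})$. This is a weakly continuous function of $S_\nu$, and its value at $c_*f\otimes f$ is $c_*$. Hence some $\nu\ge0$ with $S_\nu\le I$ has $\sum\nu a\ge c_*/2$. Lemma \ref{select} gives $\Gamma_i$ with Gram matrix within $\epsilon'$ of $I$ and $\sum_{\Gamma_i}a\ge c_*/(4R)$. Since $\sum_{\Gamma_i}|\langle f,u_\lambda\rangle|^2\le2\|P_if\|^2\le2$, we get
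\begin{equation}\label{step}
\|P_if\|^2\ge\frac{c_*}{8R},\qquad\sum_{\lambda\in\Gamma_i}\|P_{i-1}u_\lambda\|^2\le2\eta_i .
\end{equation}
The first inequality says that $\dist(g_i,V_i)^2\le(1-c_*/(8R))\dist(g_i,V_{i-1})^2$. As each $g_i$ recurs infinitely often, $\bigcup V_i$ is dense.

For finitely supported sequences on the disjoint union of the $\Gamma_i$, let $Ua=\sum a_\lambda u_\lambda$. Define $U'$ in the same way, with $u_\lambda-P_{i-1}u_\lambda$ in place of $u_\lambda$ for $\lambda\in\Gamma_i$. By \eqref{step}, $U-U'$ has Hilbert--Schmidt norm at most $\epsilon'$. Therefore $\big|\|U'a\|-\|a\|\big|\le2\epsilon'\|a\|$ when $a$ is supported on one block. The same then holds for all $a$, because $U'$ maps different blocks to orthogonal subspaces. It follows that $\big|\|Ua\|-\|a\|\big|\le\epsilon\|a\|$. In particular the $\Gamma_i$ are disjoint, and we take $\Lambda=\bigcup\Gamma_i$.
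\end{proof}

\section{Independent towers and the rank-one property}

We begin with a concentration inequality for randomly weighted frame operators.

\begin{Lem}\label{conc}
Let $\nu\ge0$ be defined on a finite set $\Omega$. Let $u_\lambda$, $\lambda\in\Omega$, be fixed vectors with $\|u_\lambda\|^2\le K$ and $S_\nu\le KI$. Let $y_1,\dots,y_M$ be independent random maps $\Omega\to\R^N$ such that, for all $\lambda$ and all real $(c_\lambda)$,
\begin{equation}\label{hyp}
\begin{gathered}
\E y_j(\lambda)=0,\qquad|y_j(\lambda)|\le KM^{-1/3},\\
\E\Big|\sum_\lambda c_\lambda\nu(\lambda)^{1/2}y_j(\lambda)\Big|^2\le KM^{-2}\sum_\lambda c_\lambda^2 .
\end{gathered}
\end{equation}
Let $F_\lambda:\R^N\to\R$ be smooth, with first and second derivatives bounded by $K$, and put $w(\lambda)=F_\lambda(\sum_jy_j(\lambda))$. Then, with $c=c(K,N)>0$,
$$
\PP\big(\|S_{\nu w}-S_{\nu\E w}\|>t\big)\le2\,\#\Omega\,\exp(-ct^2M^{1/3}),\qquad0<t\le1 .
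$$
\end{Lem}

\begin{proof}
Let $\E^{j}$ denote expectation given $y_1,\dots,y_j$. Put $d_j=\E^jw-\E^{j-1}w$ and $R_j=S_{\nu d_j}$. We have $\E^jw(\lambda)=G_\lambda(y_j(\lambda))$, where $G_\lambda$ is an average of translates of $F_\lambda$ determined by $y_1,\dots,y_{j-1}$. By Taylor's formula,
$$
d_j(\lambda)=\nabla G_\lambda(0)\cdot y_j(\lambda)+O(M^{-2/3}).
$$
Since $\|S_{\nu a}\|\le K\max|a|$ for real $a$, we have $\|R_j\|\le CM^{-1/3}$, and the error term contributes an operator of norm $O(M^{-2/3})$ to $R_j$. The linear term maps a unit vector $h$ to
$$
\sum_{i=1}^N\sum_\lambda\nu(\lambda)^{1/2}y_j^i(\lambda)\,c^i_\lambda,\qquad c_\lambda^i=\partial_iG_\lambda(0)\,\nu(\lambda)^{1/2}\langle h,u_\lambda\rangle u_\lambda ,
$$
and $\sum_\lambda\|c^i_\lambda\|^2\le C$. The last inequality in \eqref{hyp} extends to vector coefficients by expanding them in a real orthonormal basis. Thus $\E^{j-1}\|R_jh\|^2\le C(M^{-2}+M^{-4/3})$, and so $\|\sum_j\E^{j-1}R_j^2\|\le CM^{-1/3}$.

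The matrix Freedman inequality \cite[Theorem 1.2]{Tr} states that Hermitian $n\times n$ martingale differences with $\|R_j\|\le L$ and $\|\sum\E^{j-1}R_j^2\|\le V$ satisfy
$$
\PP\Big(\Big\|\sum_jR_j\Big\|\ge t\Big)\le2n\exp\Big(-\frac{t^2/2}{V+Lt/3}\Big).
$$
We apply it on the span of the $u_\lambda$.
\end{proof}

Both of our models fit the following setting. Let $\Xi$ be a compact metric space with finite Borel partitions $\cP_0,\cP_1,\dots$, each refining the previous one, which generate the Borel sets. Their elements are called {\it cells}. Let $\sigma$ be a random finite measure on $\Xi$ and let $X:\Xi\to\R^d$ be a random bounded Borel map. We put
$$
\mu=X_*\sigma,\qquad\mu_Q=X_*(\sigma|_Q),\qquad u_\lambda=e_\lambda\circ X\in L^2(\sigma)\quad(\lambda\in\Z^d).
$$

\begin{Def}\label{tower}
An {\it independent tower} for $(\sigma,X)$ consists of constants $\beta>0$ and $0<\kappa<1$ and, for each large $n$, the following data:
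\begin{itemize}
\item a non-random probability vector $\pi_n$ on a finite set $\Omega_n\subset\Z^d\setminus\{0\}$;
\item non-random integers $\ell_n,M_n\to\infty$ with $\log\#\Omega_n=o(M_n^{1/3})$;
\item a $\sigma$-field $\cG_n$ and random maps $z_Q:\Omega_n\to\C$ for $Q\in\cP_{\ell_n}$.
\end{itemize}
Writing $\nu_n(\lambda)=|\lambda|^\beta\pi_n(\lambda)$ and $\E_n=\E[\,\cdot\,|\cG_n]$, we require the following.
\begin{enumerate}
\item[(T1)] Almost surely, $\sup_n\|S_{\nu_n}\|<\infty$.
\item[(T2)] Given $\cG_n$, the pairs $(\mu_Q,z_Q)$, $Q\in\cP_{\ell_n}$, are independent.
\item[(T3)] On a $\cG_n$-event of probability tending to $1$, the $z_Q$ vanish outside a $\cG_n$-measurable family of at most $M_n$ cells, $|z_Q(\lambda)|\le M_n^{-1/3}$, and
\begin{equation}\label{decor}
\E_n\Big|\sum_\lambda c_\lambda\nu_n(\lambda)^{1/2}z_Q(\lambda)\Big|^2\le M_n^{-3}\sum_\lambda|c_\lambda|^2\qquad\text{for all }c\in\C^{\Omega_n}.
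\end{equation}
\item[(T4)] For every fixed cell $P$, these three quantities tend to $0$ in $\PP\times\pi_n$-probability:
\begin{gather*}
|\lambda|^{\beta/2}\int_Pu_\lambda\,d\sigma-\sum_{Q\subset P}z_Q(\lambda),\qquad\sum_{Q\subset P}\E_n\big[z_Q(\lambda)^2\big],\\
\dist\Big(\sum_{Q\subset P}\E_n|z_Q(\lambda)|^2,\ [\kappa\sigma(P),\kappa^{-1}\sigma(P)]\Big).
\end{gather*}
\end{enumerate}
\end{Def}

One should think of $\beta$ as the dimension of $\mu$, and of $z_Q(\lambda)$ as a trimmed version of $|\lambda|^{\beta/2}\int_Qu_\lambda\,d\sigma$.

\begin{theorem}\label{general}
Suppose that $(\sigma,X)$ has an independent tower. Then, almost surely on $\{\sigma\ne0\}$, the family $(u_\lambda)_{\lambda\in\Z^d}$ has the rank-one property in $L^2(\sigma)$, and $\mu$ is hereditarily almost spectral.
\end{theorem}

The main step is the next proposition. Fix a non-empty family $\cP\subset\cP_r$, numbers $\sigma_P>0$ for $P\in\cP$, a vector $v\in\C^{\cP}$ with $|v|\le2$, and numbers $0<\eta<1\le K$. Let $\mathcal E$ be the event
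$$
\sigma(\Xi)\le K,\qquad\sup_n\|S_{\nu_n}\|\le K,\qquad\tfrac12\sigma_P\le\sigma(P)\le2\sigma_P\ \ \text{for all }P\in\cP .
$$
We identify $\C^\cP$ with $\R^N$ and write
$$
x(\lambda)=\Big(\sigma_P^{-1/2}|\lambda|^{\beta/2}\int_Pu_\lambda\,d\sigma\Big)_{P\in\cP}.
$$

\begin{Prop}\label{interf}
There is $c_0>0$, depending only on $\kappa$, such that almost surely on $\mathcal E$ there are $n$ and $w:\Omega_n\to[0,\infty)$ with
\begin{equation}\label{goal}
S_{\nu_nw}\le6KI,\qquad\sum_\lambda\pi_n(\lambda)w(\lambda)\ge c_0,\qquad|x(\lambda)-v|\le2\eta\ \text{ if }w(\lambda)\ne0 .
\end{equation}
\end{Prop}

\begin{proof}
We construct $w$ for each $n$ so that the probability that $\mathcal E$ holds and \eqref{goal} fails tends to $0$. We drop the index $n$ from $\Omega,\pi,\nu,M$. We condition on $\cG_n$ and assume that the event in (T3) occurs. Constants $C$ and terms $o(1)$ may depend on the data fixed above, but are uniform in $\lambda$ and in the conditioning.

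\medskip

{\it Step 1: centering.} Let $Q_1,Q_2,\dots$ be the cells of the family in (T3) which lie in a member of $\cP$. If $Q_j\subset P$, let $y_j(\lambda)\in\C^\cP$ have $P$-coordinate $\sigma_P^{-1/2}(z_{Q_j}(\lambda)-\E_nz_{Q_j}(\lambda))$ and all other coordinates $0$. After adding zero maps we have $M$ independent maps satisfying \eqref{hyp}, with some constant $C$ in place of $K$.

Taking $c_\lambda=\nu(\lambda)^{1/2}\overline{\E_nz_Q(\lambda)}$ in \eqref{decor} gives $\sum_\lambda\nu(\lambda)|\E_nz_Q(\lambda)|^2\le M^{-3}$. As $\pi\le\nu$,
\begin{equation}\label{means}
\sum_\lambda\pi(\lambda)\Big(\sum_Q|\E_nz_Q(\lambda)|\Big)^2\le M^{-1}.
\end{equation}
Let $\Sigma_\lambda=\sum_j\Cov y_j(\lambda)$, a real $N\times N$ matrix, and define
$$
\Omega'=\{\lambda:\tfrac\kappa5I\le\Sigma_\lambda\le\tfrac2\kappa I\},\qquad\Omega''=\Big\{\lambda:\Big|x(\lambda)-\sum_jy_j(\lambda)\Big|\le\eta\Big\}.
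$$
The set $\Omega'$ is $\cG_n$-measurable. The matrix $\Sigma_\lambda$ is block diagonal, with one $2\times2$ block for each $P$. The real covariance matrix of a centered complex variable $y$ has eigenvalues $\frac12(\E|y|^2\pm|\E y^2|)$. Hence (T4) and \eqref{means} show that
\begin{equation}\label{most}
\pi(\Omega')\to1\quad\text{and}\quad\pi(\Omega'')\to1\quad\text{in probability on }\mathcal E .
\end{equation}

\medskip

{\it Step 2: two halves.} The entries of $\Cov y_j(\lambda)$ are $O(M^{-2/3})$. For independent random signs, Hoeffding's inequality shows that a given entry of $\sum_j\pm\Cov y_j(\lambda)$ exceeds $t$ in modulus with probability at most $2\exp(-ct^2M^{1/3})$. Since $\log\#\Omega=o(M^{1/3})$, we can fix a $\cG_n$-measurable choice of signs which makes all these entries $o(1)$, for all $\lambda$ at once.

Let $\Xi^+$ be the union of the $Q_j$ with sign $+$, and let $\Xi^-=\Xi\setminus\Xi^+$. Let $Y^\pm$ be the sum of the $y_j$ with sign $\pm$. Then $Y^+$ and $Y^-$ are independent, and $\Cov Y^\pm(\lambda)=\frac12\Sigma_\lambda+o(1)$.

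For $\lambda\in\Omega'$, let $g_\lambda$ be the centered Gaussian density with covariance $\frac12\Sigma_\lambda$. We have $\sum_j\E_n|y_j(\lambda)|^3\le CM^{-1/3}\operatorname{tr}\Sigma_\lambda=o(1)$. So Lindeberg's replacement argument gives
\begin{equation}\label{clt}
\E_n\Phi(Y^\pm(\lambda))=\int\Phi\,g_\lambda+o(1),
\end{equation}
uniformly over $\lambda\in\Omega'$ and over $\Phi$ whose derivatives of order at most $3$ are bounded by $C$.

\medskip

{\it Step 3: the weight.} Put $c_1=(1+e^{90/\kappa})^{-1}$. Let $\varphi$ be a smooth probability density on $\R^N$ supported in $B(0,\eta)$. Let $0\le\chi\le1$ be a smooth compactly supported function with $\int(1-\chi)g\le c_1/2$ for all centered Gaussian densities $g$ with covariance at most $\kappa^{-1}I$. For $\lambda\in\Omega'$ define
$$
F_\lambda(y,y')=\frac{\varphi(y+y'-v)\,\chi(y)}{g_\lambda(y)+g_\lambda(y')},
$$
and let $F_\lambda=0$ otherwise. These functions are supported in a fixed compact set, and their derivatives of order at most $3$ are bounded by $C$. Because of the denominator,
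\begin{equation}\label{marg}
\int F_\lambda(y,y')g_\lambda(y')\,dy'\le1\ \text{ for all }y,\qquad\int F_\lambda(y,y')g_\lambda(y)\,dy\le1\ \text{ for all }y'.
\end{equation}
For $\lambda\in\Omega'$ and $|v'|\le3$, Jensen's inequality for the function $1/(1+t)$ gives
$$
\int\frac{g_\lambda(y)g_\lambda(v'-y)}{g_\lambda(y)+g_\lambda(v'-y)}\,dy\ge\Big(1+\int\frac{g_\lambda(y)^2}{g_\lambda(y-v')}\,dy\Big)^{-1}=\big(1+e^{2v'\cdot\Sigma_\lambda^{-1}v'}\big)^{-1}\ge c_1 .
$$
Inserting $\chi(y)$ on the left costs at most $c_1/2$. Integrating against $\varphi(v'-v)\,dv'$, we find
\begin{equation}\label{mass}
\iint F_\lambda(y,y')g_\lambda(y)g_\lambda(y')\,dy\,dy'\ge c_1/2\qquad(\lambda\in\Omega').
\end{equation}
The bounds \eqref{marg} and \eqref{mass} do not depend on $N$ or $\eta$. We put
$$
w_0(\lambda)=F_\lambda(Y^+(\lambda),Y^-(\lambda)),\qquad w=w_0\mathbf 1_{\Omega''}.
$$
The third condition in \eqref{goal} holds by construction.

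\medskip

{\it Step 4: the upper bound.} Let $S^\pm$ denote the operators formed with the vectors $u_\lambda^\pm=u_\lambda\mathbf 1_{\Xi^\pm}$. Condition further on all pairs $(\mu_Q,z_Q)$ with $Q\subset\Xi^+$. This fixes $Y^+$ and the Gram matrix of $(u_\lambda^+)$, so we may regard these vectors as fixed. By (T2), it does not change the joint law of the $y_j$ with sign $-$.

The inequalities $\|u_\lambda^+\|^2\le K$ and $S_\nu^+\le KI$ depend only on the Gram matrix, and they hold on $\mathcal E$. When they hold, apply Lemma \ref{conc} with $t=1$ to the functions $F_\lambda(Y^+(\lambda),\cdot)$. By \eqref{clt} and \eqref{marg}, the conditional mean of $w_0(\lambda)$ is at most $2$ for large $n$. Thus, on $\mathcal E$ and outside an event of probability $o(1)$,
$$
S^+_{\nu w_0}\le(2K+1)I\le3KI .
$$
The same argument applies to $\Xi^-$. For $h\in L^2(\sigma)$ and $h^\pm=h\mathbf 1_{\Xi^\pm}$ we have
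$$
|\langle h,u_\lambda\rangle|^2\le2|\langle h^+,u^+_\lambda\rangle|^2+2|\langle h^-,u_\lambda^-\rangle|^2 .
$$
Therefore $S_{\nu w}\le S_{\nu w_0}\le6KI$.

\medskip

{\it Step 5: the lower bound.} Apply Lemma \ref{conc} in the Hilbert space $\C$, with the scalars $|\lambda|^{-\beta/2}$ as vectors. Here we regard $y_j$ as lying in the first or second factor of $\R^N\times\R^N$ according to its sign. We obtain $\sum\pi w_0-\sum\pi\,\E_nw_0\to0$ in probability. By \eqref{clt}, used in each variable, and by \eqref{mass}, we have $\E_nw_0\ge c_1/2-o(1)$ on $\Omega'$. Finally, $\sum\pi(w_0-w)\le C\pi(\Omega\setminus\Omega'')$. In view of \eqref{most}, we may take $c_0=c_1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Almost surely, Proposition \ref{interf} holds for all $r$ and $\cP$ and all rational data simultaneously. Fix such a realization with $\sigma\ne0$ satisfying (T1), and an integer $K$ bounding $\sigma(\Xi)$ and $\sup_n\|S_{\nu_n}\|$. Let $\Pi_r$ be the orthogonal projection onto the functions which are constant on the cells of $\cP_r$. Then $\Pi_r\to I$ strongly.

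Let $f$ be a unit vector, and let $\cP$ consist of the cells of $\cP_r$ with positive measure. In the orthonormal basis $\sigma(P)^{-1/2}\mathbf 1_P$, the vector $|\lambda|^{\beta/2}\Pi_ru_\lambda$ has coordinates $(\sigma_P/\sigma(P))^{1/2}x_P(\lambda)$. Take $\sigma_P$ close to $\sigma(P)$, $v$ close to the coordinate vector of $\Pi_rf$, and $\eta$ small. The proposition then gives $n$ and $w$ with
$$
\big\||\lambda|^{\beta/2}\Pi_ru_\lambda-\Pi_rf\big\|\le1/r\qquad\text{whenever }w(\lambda)\ne0 .
$$
Scale $w$ down so that $\sum\pi_nw=c_0$, and put $S^{(r)}=(6K)^{-1}S_{\nu_nw}\le I$. Since $\nu_n=|\lambda|^\beta\pi_n$,
$$
\Big\|\Pi_rS^{(r)}\Pi_r-\frac{c_0}{6K}\,\Pi_rf\otimes\Pi_rf\Big\|\to0 .
$$
Hence $S^{(r)}\to\frac{c_0}{6K}f\otimes f$ weakly. This is the rank-one property.

If $\mu(E)>0$, composition with $X$ identifies $L^2(\mu|_E)$ with a closed subspace of $L^2(\sigma)$, and the projection of $u_\lambda$ onto it is $e_\lambda$. So the unit vectors $\mu(E)^{-1/2}e_\lambda$ have the rank-one property in $L^2(\mu|_E)$, and Theorem \ref{basis} applies.
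\end{proof}

We will check (T1) by a variant of Strichartz's $L^2$ estimate for fractal measures \cite{St1}. The bound $\mu(B(x,r))\le Cr^\beta$ is false for Brownian motion \cite{DPRZ1}, so we average over scales. Put
$$
A_k=\{\lambda\in\Z^d:b^{k-1}<|\lambda|\le b^k\}.
$$

\begin{Lem}\label{bessel}
Suppose that $\Omega_n\subset A_{n+1}\cup\dots\cup A_{2n}$ and that $\pi_n\le Cn^{-1}b^{-kd}$ on $A_k$. Then {\rm(T1)} holds provided that, almost surely,
\begin{equation}\label{pot}
\sup_{x\in\R^d}\ \sum_{k=0}^nb^{k\beta}\mu(B(x,b^{-k}))=O(n).
\end{equation}
\end{Lem}

\begin{proof}
Take a smooth even $\phi$ supported in $B(0,1)$, with $\widehat\phi\ge0$ everywhere and $\widehat\phi\ge1$ on $B(0,1)$. Then $\nu_n(\lambda)\le Cn^{-1}\sum_{k=0}^{2n}b^{k(\beta-d)}\widehat\phi(b^{-k}\lambda)$. By Poisson summation, $S_{\nu_n}$ is dominated by the integral operator on $L^2(\sigma)$ with the symmetric kernel
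$$
\frac Cn\sum_{j\in\Z^d}\sum_{k=0}^{2n}b^{k\beta}\phi\big(b^k(X(t)-X(t')+j)\big).
$$
Since $X$ is bounded, only a fixed finite set of $j$ contributes. By \eqref{pot} and Schur's test, the norms are bounded in $n$.
\end{proof}

\section{Random Cantor measures}

In this section $\Xi$ is the space of infinite words, the cells are the cylinders, and $X(a_1a_2\dots)=\sum a_jb^{-j}$. We identify a finite word with its cylinder. Let $W=\lim m^{-k}\#T_k$, and let $W_w$ be the corresponding limit for the tree rooted at $w$. Then
\begin{equation}\label{rec}
W_w=m^{-1}\sum_{a\in D_w}W_{wa}.
\end{equation}
The measure \eqref{GW} is $X_*\sigma$, where $\sigma(w)=m^{-k}W_w\mathbf 1_{\{w\in T_k\}}$ for $|w|=k$. As $\#D$ is bounded, the martingale $W^{(k)}=m^{-k}\#T_k$ has a uniformly bounded exponential moment. Indeed, Hoeffding's lemma gives $\E e^{tW^{(k+1)}}\le\E e^{(t+Ct^2m^{-k})W^{(k)}}$, which can be iterated for small $t$.

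Let $\beta=\log m/\log b$ and $p_a=\PP(a\in D)$, and put $p_w=\prod_jp_{a_j}$ for $w=a_1\dots a_k$. Since $D$ is not constant, some $p_a$ lies in $(0,1)$. As $m=\sum p_a$, this means that
$$
q:=m^{-1}\sum_ap_a^2<1 .
$$
Define
\begin{gather*}
\varrho(\xi)=\E\int e_\xi\,d\mu=\prod_{j\ge1}\Big(m^{-1}\sum_ap_ae_\xi(ab^{-j})\Big),\\
\zeta_w(\xi)=m^{-1}\varrho(\xi/b)\sum_a(\mathbf 1_{\{a\in D_w\}}-p_a)\,e_\xi(a/b).
\end{gather*}
The $\zeta_w$ are independent copies of one bounded centered random function $\zeta$. For $Q\in T_\ell$, let $T_i(Q)$ be the set of words in $T_i$ which extend $Q$. Revealing one generation at a time gives the martingale expansion
\begin{equation}\label{expand}
\int_Qu_\lambda\,d\sigma=m^{-\ell}e_\lambda(x_Q)\varrho(b^{-\ell}\lambda)+\sum_{i\ge\ell}\ \sum_{w\in T_i(Q)}m^{-i}e_\lambda(x_w)\zeta_w(b^{-i}\lambda).
\end{equation}
Given $T_\ell$, the product of the terms of two different words $w$ has mean zero, with or without a complex conjugate.

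We will use the following consequence of the orthogonality of characters on $(\Z/b^i\Z)^d$:
\begin{equation}\label{sieve}
\Big\|\big(e_\lambda(x_w)\big)_{|\lambda|\le2b^k,\ |w|=i}\Big\|^2\le Cb^{d\max(i,k)} .
\end{equation}
To see it, cover the range of $\lambda$ by cubes of side $b^i$.

\begin{Lem}\label{var}
Let $t_i(\lambda)=|\lambda|^\beta m^{-i}\,\E|\zeta(b^{-i}\lambda)|^2$ and $q_1=\max(q,1/m)<1$.

{\rm(a)} The averages over $\lambda\in A_k$ of $|\lambda|^\beta m^{-i}|\varrho(b^{-i}\lambda)|^2$ and of $t_i(\lambda)$ are at most $Cq_1^{|k-i|}$.

{\rm(b)} There is $\kappa>0$ such that, for large $k$, the set
$$
A_k'=\Big\{\lambda\in A_k:\ t_k(\lambda)\ge\kappa,\ \ \sum_{i\ge0}t_i(\lambda)\le\kappa^{-1}\Big\}
$$
has at least $c\,\#A_k$ elements.
\end{Lem}

\begin{proof}
On $A_k$ we have $|\lambda|^\beta\le m^k$. This gives the first bound for $i\ge k$. For $i<k$, keep only $k-i$ factors of $\varrho$:
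$$
|\varrho(b^{-i}\lambda)|\le m^{i-k}\Big|\sum_{|w|=k-i}p_we_\lambda(b^{-i}x_w)\Big| .
$$
The points $b^{-i}x_w$ correspond to distinct words of length $k$. By \eqref{sieve}, the mean square of the right side is at most $Cm^{2(i-k)}\sum p_w^2=C(q/m)^{k-i}$. This proves the first bound. The second follows because $|\zeta(\xi)|\le C|\varrho(\xi/b)|$.

The function $\E|\zeta(\xi)|^2$ is real-analytic. It is not identically zero, since $\varrho(0)=1$ and $\sum p_a(1-p_a)>0$. So it is bounded below on some ball inside $\{1/b<|\xi|<1\}$. Hence $t_k\ge c$ on a fixed proportion of $A_k$. By (a) and Markov's inequality, the condition on $\sum t_i$ removes a proportion $O(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thGW}]
By Theorem \ref{general}, it is enough to construct an independent tower. To sample from $\pi_n$, choose $k$ uniformly in $\{n+1,\dots,2n\}$ and then $\lambda$ uniformly in $A_k'$. Condition (T1) follows from Lemma \ref{bessel} and Proposition \ref{potGW}.

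Let $0<\delta\le1/5$ be a small constant, $\ell=\lfloor\delta n\rfloor$ and $M=\lceil nm^\ell\rceil$. Then $\PP(\#T_\ell>M)\le1/n$. Let $\cG_n$ be generated by the $D_w$ with $|w|<\ell$. Call a word $w=Qw'$, with $|Q|=\ell$, {\it light} if $p_{w'}\le q^{n/2}$. For $i\ge n-\sqrt n$ and large $n$, the other words of length $i$ which extend $Q$ satisfy
\begin{equation}\label{heavy}
\sum_{Qw'\text{ not light}}m^{\ell-i}p_{w'}\le q^{-n/2}\sum_{|w'|=i-\ell}m^{\ell-i}p_{w'}^2=q^{i-\ell-n/2}\le q^{n/4}.
\end{equation}
The sum of $m^{\ell-i}p_{w'}$ over all $w'$ is $1$. For $Q\in T_\ell$ and $\lambda\in A_k'$, define
$$
z_Q'(\lambda)=|\lambda|^{\beta/2}\sum_{|i-k|\le\sqrt n}\ \sum_{\substack{w\in T_i(Q)\\ w\text{ light}}}m^{-i}e_\lambda(x_w)\zeta_w(b^{-i}\lambda).
$$
Let $z_Q=z_Q'$ if $\max_\lambda|z_Q'(\lambda)|\le M^{-1/3}$. Let $z_Q=0$ otherwise, and also when $Q\notin T_\ell$. Different cells depend on disjoint subtrees, so (T2) holds.

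\medskip

For (T3), first let $c$ be supported on a single $A_k'$. There $\nu_n(\lambda)|\lambda|^\beta\le Cm^{2k}b^{-kd}$. By orthogonality and \eqref{sieve},
\begin{align*}
\E_n\Big|\sum_\lambda c_\lambda\nu_n^{1/2}z'_Q\Big|^2
&\le\sum_{|i-k|\le\sqrt n}q^{n/2}m^{-2i}\,\E\sum_{|w|=i}\Big|\sum_\lambda c_\lambda\nu_n^{1/2}|\lambda|^{\beta/2}\zeta(b^{-i}\lambda)e_\lambda(x_w)\Big|^2\\
&\le q^{n/2}e^{C\sqrt n}\sum_\lambda|c_\lambda|^2 .
\end{align*}
A general $c$ costs a further factor $n$, and replacing $z_Q'$ by $z_Q$ only decreases the left side. So \eqref{decor} holds for large $n$ if $\delta$ is small.

\medskip

Next we show that the truncation does not affect (T4). Given $T_i$, the part of $z_Q'(\lambda)$ coming from level $i$ is a sum of at most $\#T_i(Q)$ independent centered terms of size $O(m^{k/2-i})$. For fixed $p$, its $L^p$ norm given $\cG_n$ is therefore at most $C_pm^{k/2-i}m^{(i-\ell)/2}$. Hence $\|z'_Q(\lambda)\|_p\le M^{-1/2}e^{o(n)}$. Both $M$ and $\#\Omega_n$ grow exponentially in $n$. Taking $p$ large, Markov's inequality and a union bound give $\PP(z_Q\ne z_Q'\,|\,\cG_n)\le M^{-10}$. By Cauchy--Schwarz, also $\E_n|z_Q(\lambda)-z_Q'(\lambda)|^2\le M^{-5}$. So it suffices to check (T4) for $z_Q'$.

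For the first quantity in (T4), we use \eqref{expand}. The leading terms contribute at most $m^{-\ell}\#T_\ell\cdot|\lambda|^{\beta/2}|\varrho(b^{-\ell}\lambda)|$. By Lemma \ref{var}, the second factor has $\pi_n$-mean square at most $Cm^\ell q_1^{n-\ell}$, which tends to $0$ if $\delta$ is small. By Lemma \ref{var} and \eqref{heavy}, the other omitted terms have total mean square $O(q_1^{\sqrt n}+q^{n/4})$.

For the second quantity,
$$
\big|\E_n[z'_Q(\lambda)^2]\big|\le m^{-\ell}\sum_{|i-k|\le\sqrt n}t_i(\lambda)\Big|\sum_{\substack{Qw'\text{ light}\\|Qw'|=i}}m^{\ell-i}p_{w'}e_{2\lambda}(x_{Qw'})\Big| .
$$
Here $t_i\le1/\kappa$. By \eqref{sieve}, the inner sum has mean square at most $Cb^{d\sqrt n}m^{\ell-i}$ over $A_k'$. This is exponentially small, while $m^{-\ell}\#T_\ell$ stays bounded.

For the third quantity, \eqref{heavy} gives
$$
\sum_{Q\subset P}\E_n|z_Q'(\lambda)|^2=(1+o(1))\,m^{-\ell}\#\{Q\in T_\ell:Q\subset P\}\sum_{|i-k|\le\sqrt n}t_i(\lambda).
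$$
The normalized count tends to $\sigma(P)$, and the last sum lies in $[\kappa,1/\kappa]$.
\end{proof}

\begin{Example}
Let $d=1$ and $b=3$. Let $D=\{0,2\}$ with probability $1-p$ and $D=\{0,1\}$ with probability $p$. At level $k$ there are $2^k$ triadic intervals, each of mass $2^{-k}$. For $p=0$ we get the one-third Cantor measure, which has no Fourier frame \cite{DLT}. For every $0<p<1$, the measure is almost surely hereditarily almost spectral.
\end{Example}

\begin{Example}
In Mandelbrot's fractal percolation, each of the $b^d$ digits belongs to $D$ independently with probability $p$. Theorem \ref{thGW} covers the whole range $b^{-d}<p<1$.
\end{Example}

\section{Images under stable processes}

We now take $\Xi=[0,1]$ with the dyadic partitions, $b=2$ and $\beta=\alpha s$. We recall some standard facts \cite{Sa}. We have $\E e_\xi(X_t)=e^{-t\psi(\xi)}$, where $\psi$ is positively homogeneous of degree $\alpha$ and
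$$
c|\xi|^\alpha\le\operatorname{Re}\psi(\xi)\le|\psi(\xi)|\le C|\xi|^\alpha .
$$
The variable $X_t$ has a continuous density $p_t$, and
\begin{equation}\label{stable}
p_t\le Ct^{-d/\alpha},\qquad\PP(|X_t|>R)\le CtR^{-\alpha}.
\end{equation}
The regularity of $\sigma$ gives
\begin{equation}\label{kernel}
\sup_t\int\big|e^{-|t-t'|\psi(\xi)}\big|\,d\sigma(t')\le C(1+|\xi|)^{-\beta}.
\end{equation}
Part (a) of the next lemma is Kahane's moment estimate \cite{Ka}.

\begin{Lem}\label{moments}
{\rm(a)} For Borel $J\subset[0,1]$, $\xi\in\R^d$ and integers $p\ge1$,
$$
\E\Big|\int_Je_\xi(X_t)\,d\sigma(t)\Big|^{2p}\le C_p\,\sigma(J)^p(1+|\xi|)^{-p\beta}.
$$

{\rm(b)} Let $J$ be an interval and $|\xi|\ge1$. For $p=1$ the left side is at least $c|\xi|^{-\beta}\sigma(J')$, where $J'$ consists of the points of $J$ at distance at least $|\xi|^{-\alpha}$ from its ends.
\end{Lem}

\begin{proof}
(a) Expand the power and order the times as $t_1<\dots<t_{2p}$. In the phase $\sum\pm\xi\cdot X_{t_j}$, the increment over $[t_{2j-1},t_{2j}]$ occurs with an odd multiple of $\xi$. So the expectation has modulus at most $\prod_j\exp(-c|\xi|^\alpha(t_{2j}-t_{2j-1}))$. Now integrate each pair as in \eqref{kernel}.

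(b) Write $\psi(\xi)=a+ia'$. The second moment is the energy of $\sigma|_J$ for the kernel $e^{-a|t|}\cos(a't)$. Since $|a'|\le Ca$, the Fourier transform of this kernel is at least a constant multiple of that of $e^{-a|t|}$. The energy is thus at least $c\iint_{J\times J}e^{-a|t-t'|}d\sigma(t)d\sigma(t')\ge c|\xi|^{-\beta}\sigma(J')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thX}{\rm(a)}]
Again we construct an independent tower. To sample from $\pi_n$, choose $k$ uniformly in $\{n+1,\dots,2n\}$ and then $\lambda$ uniformly in $A_k$. Condition (T1) follows from Lemma \ref{bessel} and Proposition \ref{potX}. Since $\beta<d$, the quantity $\max\nu_n\le C2^{-n(d-\beta)}$ is exponentially small.

Let $\ell=\lfloor\delta n\rfloor$ with $\delta>0$ small. Let $M=\lceil C2^{\ell s}\rceil$ bound the number of $Q\in\cP_\ell$ with $\sigma(Q)>0$. Each $Q$ has measure $O(1/M)$. Remove from both ends of $Q$ a margin of length $\theta=4^{-\ell}$, and call the remaining interval $Q^\circ$. Put
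$$
z'_Q(\lambda)=|\lambda|^{\beta/2}\int_{Q^\circ}e_\lambda(X_t)\,d\sigma(t),\qquad z_Q(\lambda)=z_Q'(\lambda)\mathbf 1_{\{|z'_Q(\lambda)|\le M^{-1/3}\}} .
$$
Let $\cG_n$ be generated by the increments of $X$ over the whole intervals $Q\in\cP_\ell$, together with all increments inside each $Q^\circ$. The values of $X$ at the ends of the $Q$ are $\cG_n$-measurable. Independence of increments gives (T2).

Let $U_Q$ be the increment of $X$ over the left margin of $Q$. Then $z_Q(\lambda)$ is $e_\lambda(U_Q)$ times a $\cG_n$-measurable number of modulus at most $1$. The sum $\Delta_Q$ of the increments over the two margins is $\cG_n$-measurable, and the conditional density of $U_Q$ is
$$
p_\theta(x)\,p_\theta(\Delta_Q-x)/p_{2\theta}(\Delta_Q).
$$
We have $\PP(p_{2\theta}(\Delta_Q)<\theta)\le\PP(|\Delta_Q|>1)+C\theta\le C\theta$. So with probability tending to $1$, all the denominators are at least $\theta$. The periodization of $p_\theta$ is bounded by $\sum_\lambda|e^{-\theta\psi(\lambda)}|\le C\theta^{-d/\alpha}$. On this event, the conditional density of $U_Q$ modulo $\Z^d$ is therefore at most $L=C\theta^{-1-2d/\alpha}$. Parseval's identity gives
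$$
\E_n\Big|\sum_\lambda c_\lambda e_\lambda(U_Q)\Big|^2\le L\sum_\lambda|c_\lambda|^2,\qquad\sum_\lambda|\E_ne_\lambda(U_Q)|^2\le L .
$$
Choose $\delta$ so small that $L\max\nu_n\le M^{-3}$ and $2^{-\alpha n}\le\theta$ for large $n$. The first inequality then gives (T3). The second shows that $|\E_n[z_Q(\lambda)^2]|\le|\E_ne_{2\lambda}(U_Q)|$ has $\pi_n$-mean at most $M^{-3/2}$. This settles the second quantity in (T4).

By Lemma \ref{moments}(a) with $p=4$, for each $\lambda$,
$$
\sum_Q\PP\big(z_Q(\lambda)\ne z_Q'(\lambda)\big)\le CM\cdot M^{8/3}M^{-4}\to0 .
$$
The points within $2\theta$ of an end of some $Q$ have total measure $O(M\theta^s)=o(1)$. So Lemma \ref{moments}(a), applied to the union of the margins in $P$, settles the first quantity.

Finally, $\E_n|z_Q(\lambda)|^2=|z_Q(\lambda)|^2$. The variables $|z'_Q(\lambda)|^2$, $Q\subset P$, are independent. By Lemma \ref{moments}, their sum has variance $O(1/M)$ and mean between $c\sigma(P)-o(1)$ and $C\sigma(P)$. This settles the third quantity, and Theorem \ref{general} applies.
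\end{proof}

\begin{Example}
Let $X$ be Brownian motion in $\R^d$, $d\ge3$, and let $\sigma$ be Lebesgue measure. We can apply Theorem \ref{basis} directly in $L^2(\sigma)$. Almost surely, for each $0<\epsilon<1$ there is $\Lambda\subset\Z^d$ such that the functions $t\mapsto e^{2\pi i\lambda\cdot X_t}$, $\lambda\in\Lambda$, form a Riesz basis of $L^2[0,1]$ with bounds $(1\pm\epsilon)^2$.
\end{Example}

\begin{Example}
On the line, the Brownian images with $s<1/2$ are Kahane's Salem measures of dimension $2s$ \cite{Ka}. They are almost surely hereditarily almost spectral. The same is true of the local time measure on the zeros of linear Brownian motion in $[0,1]$. Indeed, the inverse local time $(\tau_t)$ is a $\frac12$-stable subordinator. Apply the theorem to $X_t=\tau_{Nt}$ for every integer $N\ge1$, choose $N$ with $\tau_N>1$, and restrict to $[0,1]$.
\end{Example}

\section{Non-spectral measures and measures without Fourier frames}

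In this section $\mu$ is the measure \eqref{image}, and $\widehat\mu(\xi)=\int e_{-\xi}\,d\mu$. Almost surely $\mu$ has no atoms, because $\PP(X_t=X_{t'})=0$ for $t\ne t'$. So $L^2(\mu)$ is infinite-dimensional.

\begin{Lem}\label{analytic}
Almost surely, no non-zero real-analytic function on $\R^d$ vanishes on $\supp\mu$.
\end{Lem}

\begin{proof}
In each open interval $J$ with rational ends and $\sigma(J)>0$, fix infinitely many disjoint non-degenerate intervals with ends in $\supp\sigma$. Almost surely $X$ is continuous at all these ends, so it maps them into $\supp\mu$. The directions of the corresponding increments are independent copies of $X_1/|X_1|$. Hence, for every $J$, they are almost surely dense in the support of this law, which spans $\R^d$.

Suppose that a non-zero analytic function vanishes on $\supp\mu$. Passing to a suitable derivative, we find $g$ which vanishes on $\supp\mu$ and has $\nabla g(x_0)\ne0$ at some $x_0\in\supp\mu$. Then all chords of $\supp\mu$ in a small neighborhood $U$ of $x_0$ are almost orthogonal to $\nabla g(x_0)$. But $\mu(U)>0$ and $X$ has only countably many discontinuities. So $X(J)\subset U$ for one of our intervals $J$, a contradiction.
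\end{proof}

\begin{proof}[Proof of Theorem \ref{thNS}]
We first note that there are real random variables $\gamma_l$ and random bounded paths $\chi_l:[0,1]\to\R^d$ with two properties.
\begin{enumerate}
\item[(i)] For each $L$, the vector $(\gamma_1,\dots,\gamma_L)$ has a density, conditionally on $\chi_1,\dots,\chi_L$ and on $X-\sum_{l\le L}\gamma_l\chi_l$.
\item[(ii)] Almost surely, every bounded Borel $h:[0,1]\to\R^d$ with $\int h\cdot\chi_l\,d\sigma=0$ for all $l$ vanishes $\sigma$-almost everywhere.
\end{enumerate}
For $\alpha=2$, use the L\'evy--Ciesielski expansion in Schauder functions. For $\alpha<2$, let $\gamma_l$, $\tau_l$ and $v_l$ be the size, time and direction of the $l$-th largest jump in $[0,1]$, and let $\chi_l=v_l\mathbf 1_{[\tau_l,1]}$. The sizes form a Poisson process with intensity $cr^{-1-\alpha}dr$, independent of the independent and identically distributed pairs $(\tau_l,v_l)$. The jumps determine $X$, so (i) follows. The pairs are dense in $[0,1]\times V$ for a set $V$ which spans $\R^d$. So in (ii), the continuous function $t\mapsto\int_t^1h\,d\sigma$ must vanish.

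Let $O$ be the open set of $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_d)\in(\R^d)^d$ for which, with $\lambda_0=0$, the differences $\lambda_i-\lambda_j$, $i\ne j$, are distinct. For a bounded path $x$, put
$$
\Psi(x,\boldsymbol\lambda)=\Big(\int e_{\lambda_j-\lambda_i}(x_t)\,d\sigma(t)\Big)_{0\le i<j\le d}\in\R^{d(d+1)} .
$$
By greedy selection, every infinite subset of $\R^d$ contains $d+1$ points with distinct differences. For $d=1$, any two points will do. It is therefore enough to show that almost surely $\Psi(X,\cdot)$ has no zero in $O$.

Fix $x,\chi_1,\dots,\chi_L$. Consider the pairs $(\gamma,\boldsymbol\lambda)\in\R^L\times O$ at which $\Psi(x+\sum\gamma_l\chi_l,\boldsymbol\lambda)$ vanishes and its derivative in $\gamma$ is onto. They form a manifold of dimension $L+d^2-d(d+1)<L$, whose projection to $\R^L$ is a null set. By (i), almost surely there is no zero of $\Psi(X,\cdot)$ in $O$ at which the derivatives in the directions $\chi_1,\chi_2,\dots$ span $\R^{d(d+1)}$.

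If these derivatives fail to span at some $\boldsymbol\lambda\in O$, they are annihilated by a non-zero linear functional. This gives $G=\operatorname{Re}\sum_{i<j}c_{ij}e_{\lambda_j-\lambda_i}$, with $(c_{ij})\ne0$, such that $\int\nabla G(X_t)\cdot\chi_l(t)\,d\sigma(t)=0$ for all $l$. By (ii), $\nabla G=0$ on $\supp\mu$. But $G$ is not constant, because the differences are distinct. By Lemma \ref{analytic}, this almost surely does not happen.
\end{proof}

We turn to Theorem \ref{thX}(b). In the critical case we combine the averaging argument of \cite{ILLW} with the counting argument used in \cite{Shi,LL}. There is only a logarithmic gain here, so we use a sixth moment in place of pointwise Fourier decay.

\begin{proof}[Proof of Theorem \ref{thX}{\rm(b)}]
{\it The case $\beta>d$.} Since $\beta\le2$, we have $d=1$. Let $\mu=\sum_{k\ge0}f_k$ be a smooth Littlewood--Paley decomposition. For $k\ge1$, the function $f_k$ is real, with spectrum in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. For even $p$, write $\int f_k^p$ as an integral over $\xi_1+\dots+\xi_p=0$, and put $\eta_j=\xi_1+\dots+\xi_j$ and $\eta_0=0$. Ordering the $p$ times and using \eqref{kernel}, we get
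$$
\E\int f_k^p\,dx\le C_p\int_{\{|\eta_j-\eta_{j-1}|\ge2^{k-1}\ \text{for all }j\}}\ \prod_{j=1}^{p-1}(1+|\eta_j|)^{-\beta}\,d\eta\le C_p2^{-k(\beta-1)p/2}.
$$
The last step holds because each of the $p/2$ pairs $(\eta_0,\eta_1),(\eta_2,\eta_3),\dots$ has a member of modulus at least $2^{k-2}$. By Bernstein's inequality, $\|f_k\|_\infty\le C2^{k/p}\|f_k\|_p$. Taking $p$ large, we obtain $\sum\E\|f_k\|_\infty<\infty$.

So $\mu$ almost surely has a continuous density with compact support. By Lai's theorem \cite{Lai}, a compactly supported density which admits a Fourier frame is essentially bounded below on the set where it is positive. A non-zero continuous one is not.

\medskip

{\it The case $\beta=d$.} Put
$$
I_n=\int_{|\xi|\le2^{n+2}}|\widehat\mu|^2\,d\xi,\qquad J_k=\Big(2^{2kd}\int_{2^{k-2}\le|\xi|\le2^{k+1}}|\widehat\mu|^6\,d\xi\Big)^{1/3}.
$$
Lemma \ref{moments}(a) gives $\E I_n\le Cn$ and $\E J_k\le C$. Together with Proposition \ref{thick}, this shows that almost surely
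\begin{equation}\label{three}
\liminf_n\frac{I_n}{n^2}=0,\qquad\sum_kk^{-4/3}J_k<\infty,\qquad\sup_x\mu(B(x,2^{-k}))\ge ck^22^{-kd}
\end{equation}
for all large $k$. Fix such a realization, and suppose that $\Lambda$ gives a frame with bounds $A,B$.

If $E$ is a ball of radius $2^{-k-3}$ and $|\lambda|\le2^k$, then $|\langle\mathbf 1_E,e_\lambda\rangle|\ge\mu(E)/2$. The upper frame bound and \eqref{three} give
$$
N_k:=\#\{\lambda\in\Lambda:|\lambda|\le2^k\}\le Ck^{-2}2^{kd}.
$$
Testing on $e_\xi$ gives $A\le\sum_\lambda|\widehat\mu(\lambda-\xi)|^2\le B$ for all $\xi$. Since $|\widehat\mu|\ge\frac12$ near $0$, the upper bound shows that each unit ball contains $O(1)$ points of $\Lambda$.

Now average the lower bound over $|\xi|\le2^n$. The frequencies with $|\lambda|\le2^{n+1}$ contribute at most $C2^{-nd}N_{n+1}I_n\le Cn^{-2}I_n$. For $k\ge n+2$, those with $2^{k-1}<|\lambda|\le2^k$ contribute $\int|\widehat\mu|^2h_k$, where
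$$
h_k=\frac1{|B(0,2^n)|}\sum_{\lambda\in\Lambda,\ 2^{k-1}<|\lambda|\le2^k}\mathbf 1_{B(\lambda,2^n)} .
$$
This function is bounded by $C$, has integral at most $N_k$, and is supported in the annulus defining $J_k$. By H\"older's inequality,
$$
\int|\widehat\mu|^2h_k\le C2^{-2kd/3}J_kN_k^{2/3}\le Ck^{-4/3}J_k .
$$
Thus $A\le Cn^{-2}I_n+C\sum_{k\ge n+2}k^{-4/3}J_k$ for every $n$, which contradicts \eqref{three}.
\end{proof}

\begin{Rem}
Theorem \ref{thNS} has no analogue for the whole class in Theorem \ref{thGW}. If $d=2$ and $D$ has exactly one digit in each column, then $\Z\times\{0\}$ gives an orthonormal basis. We do not determine here which Galton--Watson measures are spectral.
\end{Rem}

\section{Appendix: Heavy balls}

We prove \eqref{pot} for both models, and then the lower bound needed in the critical case.

\begin{Prop}\label{potGW}
The measure \eqref{GW} almost surely satisfies \eqref{pot} with $\beta=\log m/\log b$.
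\end{Prop}

\begin{proof}
Given $x$, let $\mathcal N$ be the set of words $w$ with $|w|\le n$ whose closed cube $x_w+[0,b^{-|w|}]^d$ meets $B(x,b^{-|w|})$. This set is closed under taking prefixes and has at most $4^d$ words of each length. So there are at most $C^n$ possibilities for $\mathcal N$. The sum in \eqref{pot} is at most $\sum_{w\in\mathcal N}W_w$.

Let $\partial\mathcal N$ consist of the words outside $\mathcal N$ whose parent is in $\mathcal N$. Iterating \eqref{rec} gives
$$
\sum_{w\in\mathcal N}W_w\le\frac1{m-1}\sum_{w\in\partial\mathcal N}W_w .
$$
No word of $\partial\mathcal N$ is a prefix of another. So the last sum consists of at most $Cn$ independent copies of $W$, and it exceeds $Ln$ with probability at most $C^ne^{-cLn}$. For large $L$, a union bound and the Borel--Cantelli lemma finish the proof.
\end{proof}

\begin{Prop}\label{potX}
If $\beta=\alpha s<d$, the measure \eqref{image} almost surely satisfies \eqref{pot} with $b=2$.
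\end{Prop}

\begin{proof}
Fix $x$ and $n$. Let $B_k=B(x,2^{1-k})$. Put $E_k=B_k\setminus B_{k+1}$ for $0\le k<n$, and $E_n=B_n$. Then
$$
\sum_{k=0}^n2^{k\beta}\mu(B_k)\le CV,\qquad\text{where }V=\sum_{k=0}^n2^{k\beta}\mu(E_k).
$$
We claim that, for some $\gamma>0$,
\begin{equation}\label{inward}
2^{k\beta}\int_t^1\PP(y+X_{t'-t}\in B_k)\,d\sigma(t')\le
\begin{cases}C&\text{for all }y,\\ C2^{-\gamma(k-i)}&\text{if }y\in E_i,\ k\ge i+2.\end{cases}
\end{equation}
For $j\in\Z$, the times with $2^j\le2^{\alpha k}(t'-t)<2^{j+1}$ have measure at most $C2^{js}2^{-k\beta}$. At these times the probability is at most $C\min(1,2^{-jd/\alpha})$, by \eqref{stable}. As $0<s<d/\alpha$, summing over $j$ gives the first bound. In the second case, $y$ is at distance at least $2^{-i-1}$ from $B_k$. So the probability is also at most $C2^{j-\alpha(k-i)}$. Using this for $j\le\alpha(k-i)/4$, and the earlier bound for larger $j$, proves the claim.

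By \eqref{inward} and the Markov property,
$$
\E V^p\le p!\,C^p\sum_{0\le k_1,\dots,k_p\le n}\ \prod_{j=2}^p2^{-\gamma\max(k_j-k_{j-1},0)}.
$$
Since $\max(a,0)=(a+|a|)/2$, the product is at most $2^{\gamma n/2}\prod_j2^{-\gamma|k_j-k_{j-1}|/2}$. Hence $\E V^p\le p!\,C^p(n+1)2^{\gamma n/2}$, and $\E e^{cV}\le C2^{\gamma n}$.

Let $x$ run through a $2^{-n}$-net of $B(0,n)$ with at most $C^n$ points. By a union bound and the Borel--Cantelli lemma, almost surely $V=O(n)$ uniformly on the net. If $|x'-x|\le2^{-n}$, then $B(x',2^{-k})\subset B_k$ for all $k\le n$. Since $\supp\mu$ is bounded, \eqref{pot} follows.
\end{proof}

For planar Brownian motion the next statement is due to Dembo, Peres, Rosen and Zeitouni \cite{DPRZ2}, who also found the sharp constant.

\begin{Prop}\label{thick}
If $\alpha s=d$, then almost surely $\sup_x\mu(B(x,2^{-k}))\ge ck^22^{-kd}$ for all large $k$.
\end{Prop}

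\begin{proof}
Either $d=\alpha=2$, or $d=1$ and $\alpha\ge1$. In both cases $p_1(0)>0$. In the second case this holds because $p_1(0)=2\Gamma(1+1/\alpha)\operatorname{Re}\big(\psi(1)^{-1/\alpha}\big)$ and $|\arg\psi(1)|<\pi/2$. By scaling, there is $C_0$ such that
\begin{equation}\label{return}
\PP(|y+X_t|\le r)\ge cr^dt^{-s}\qquad\text{if }|y|\le r\text{ and }t\ge C_0r^\alpha .
\end{equation}
Let $r=2^{-k}$ and $\tau=r^{\alpha/2}$. For $t_0\in\supp\sigma$, put
$$
Y=r^{-d}\,\sigma\{t:\ |t-t_0|\le\tau,\ |X_t-X_{t_0}|\le2r\}.
$$
We have $\int\min(r^{-d},|t-t'|^{-s})\,d\sigma(t')\le Ck$ for all $t$. Treating the two sides of $t_0$ separately, ordering the times and using \eqref{stable}, we get $\E Y^p\le p!\,(Ck)^p$.

For a lower bound, let $g_1,\dots,g_p$ be the gaps between consecutive points of $\{t_0,t_1,\dots,t_p\}$. Require that all $X_{t_j}$ lie within $r$ of the value at the earliest of these times. By \eqref{return},
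\begin{equation}\label{gaps}
\E Y^p\ge c^p\int(g_1\cdots g_p)^{-s}\,d\sigma(t_1)\cdots d\sigma(t_p),
\end{equation}
where the integral is over the tuples with all $|t_j-t_0|\le\tau$ and all $g_j\ge C_0r^\alpha$.

Fix $R\ge4$ such that $\sigma\{t:\delta/R<|t-t'|\le\delta\}\ge c\delta^s$ for $t'\in\supp\sigma$ and $\delta\le1$. Let $\delta_i=\tau R^{-2i}$ for $1\le i\le L$, where $L\ge ck$ is maximal with $\delta_L/R\ge C_0r^\alpha$. We build a set $\mathcal T$ of tuples as follows. Choose $i_1<\dots<i_p\le L$. For $j=1,\dots,p$, choose one of $t_0,\dots,t_{j-1}$ as a parent, and take $t_j\in\supp\sigma$ at a distance in $(\delta_{i_j}/R,\delta_{i_j}]$ from it.

By induction, $t_j$ and its parent form the unique closest pair among $t_0,\dots,t_j$. So different choices of scales and parents give disjoint sets of tuples, all in the domain of \eqref{gaps}. Inserting $t_j$ multiplies the product of the gaps by at most $\delta_{i_j}$. For $p\le L/2$, the integral over $\mathcal T$ is therefore at least
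$$
\binom Lp\,p!\,c^p\ge(ck)^p .
$$
At most $2^p$ permutations of a given tuple lie in $\mathcal T$, since at each stage the last point must belong to the closest pair. The integrand and the domain in \eqref{gaps} are symmetric. Hence $\E Y^p\ge p!\,(ck)^p$.

By the Paley--Zygmund inequality applied to $Y^p$,
$$
\PP(Y\ge cpk)\ge\frac{(\E Y^p)^2}{4\,\E Y^{2p}}\ge e^{-Cp}.
$$
Take $p=\lfloor c'k\rfloor$, with $c'>0$ so small that $p\le L/2$ and $e^{-Cp}\ge r^{d/4}$. There are at least $c\tau^{-s}=cr^{-d/2}$ points $t_0\in\supp\sigma$ which are $3\tau$-separated, and their variables $Y$ are independent. The probability that all of them are below $ck^2$ is thus at most $\exp(-cr^{-d/4})$. The Borel--Cantelli lemma gives the result for balls of radius $2r$, which is enough.
\end{proof}

\end{document}
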